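\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[matrix,arrow]{xy}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}

\newcommand{\map}{\rightarrow}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\numberwithin{equation}{section}

\begin{document}

\title[The rate of convergence in Lin's theorem]
{$C_2$-equivariant stable stems and the rate of convergence in Lin's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55Q91, 55Q45, 55P42, 55R80}

\keywords{stable homotopy group, equivariant stable homotopy theory,
Segal conjecture, stunted projective space, Kervaire invariant}

\begin{abstract}
We determine the rate of convergence in Lin's theorem, and hence the extent of
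$\rho$-divisibility in the $C_2$-equivariant stable stems, up to absolute
constants. The rate is exponential in degree $-2$. In every other degree $n$ it
is linear, with slope comparable to the exponent of the classical
$(n+2)$-stem. We also show that the projective space form of the strong Kervaire
invariant problem can always be solved on the top eighth of the cells.
\end{abstract}

\maketitle

\section{Introduction}

Belmont, Guillou, and Isaksen \cite{BGI} proved that the $2$-primary
$C_2$-equivariant stable stem $\pi^{C_2}_{s,w}$ agrees with its $\R$-motivic
counterpart when $2w-s<5$ and $(s,w)\neq(0,2)$. This article concerns the
opposite extreme, in which the weight $w$ is large compared to the coweight
$n=s-w$.

Let $P_{-w}$ be the stunted real projective spectrum with one cell in each
dimension at least $-w$. Isotropy separation gives a map
$\iota\colon S^{-1}\map P_{-w}$ and an exact sequence
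\begin{equation}
\label{eq:isotropy}
\pi_{n+1}\xrightarrow{\ \iota\ }\pi_nP_{-w}\longrightarrow\pi^{C_2}_{n+w,w}
\xrightarrow{\ \Phi\ }\pi_n\xrightarrow{\ \iota\ }\pi_{n-1}P_{-w}.
\end{equation}
Here $\pi_*$ denotes the classical stable stems. The kernel of $\Phi$ is the
$\rho$-power torsion, and multiplication by $\rho$ corresponds to the projection
$P_{-w-1}\map P_{-w}$.

Lin's theorem \cite{Lin} \cite{LDMA}, which is the Segal conjecture for $C_2$,
says that $\iota$ identifies the limit of the spectra $P_{-w}$ with the
$2$-complete $(-1)$-sphere. Thus no non-zero element of $\pi^{C_2}_{*,*}$ is
infinitely divisible by $\rho$. The theorem does not say how divisible an
element can be. For elements with non-zero image under $\Phi$, this asks for the
degree of a Mahowald invariant \cite{MR93}. That case is the subject of
Landweber's theorem in coweight $0$ \cite{Landweber} and of the
Bredon--L\"offler conjecture \cite{BG}. For $\rho$-power torsion elements, there
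are computations in a range \cite{GI}, but we know of no sharp general estimate.

We will prove Lin's theorem with an error term. Up to a constant factor in the
index $w$, the tower $\pi_nP_{-w}$ consists of two copies of the stable stems.
One comes from $S^{-1}$. The other comes from $S^{-2}$, and it disappears in the
limit only because it is multiplied by $2$ each time that $w$ is halved.

Everything is localized at $2$. For $j\geq1$, we write $P[j]$ for $P_{1-2^j}$.

\begin{thm}
\label{thm:main}
There are elements $\zeta_j$ of $\pi_{-2}P[j]$ such that $\zeta_{j+1}$ projects
to $2\zeta_j$, and such that the following hold whenever $|n|<2^j$.
\begin{enumerate}
\item
Every element in the image of $\pi_nP[j+13]\map\pi_nP[j]$ has the form
$\iota\alpha+\zeta_j\beta$, with $\alpha$ in $\pi_{n+1}$ and $\beta$ in
$\pi_{n+2}$.
\item
If $\iota\alpha+\zeta_{j+7}\beta=0$ in $\pi_nP[j+7]$, then $\alpha$ and
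$2^8\beta$ are divisible by $2^{2^{j+3}}$. In particular, each of them is zero
unless it belongs to the $0$-stem.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{prop:finite} provides such elements for $j\leq j_0$, where
$j_0$ is arbitrary. The groups $\pi_{-2}P[j]$ are finite, so K\"onig's lemma
yields an infinite sequence. The last sentence holds because $2^m$ annihilates
$\pi_m$ when $m>0$.
\end{proof}

The proof does not use Lin's theorem, which follows from Theorem \ref{thm:main}
by passing to the limit.

Let $\mu(n,w)$ be the least $w'\geq w$ such that the image of
$\pi_nP_{-w'}\map\pi_nP_{-w}$ equals the image of $\iota$. This function
measures the rate of convergence in Lin's theorem.

\begin{thm}
\label{thm:rate}
Let $w\geq2^8(|n|+1)$.
\begin{enumerate}
\item
If $n\neq-2$ and $e$ is the exponent of the finite group $\pi_{n+2}$, then
\[
2^{-10}\,e\,w\leq\mu(n,w)\leq2^{14}\,e\,w.
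\]
\item
If $n=-2$, then $2^{w/32-10}\,w\leq\mu(n,w)\leq2^{w+14}\,w$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $j$ with $2^{j+7}\leq w<2^{j+8}$, so that $|n|<2^j$. By part (1) of
Theorem \ref{thm:main}, the image of $\pi_nP[j+m+21]$ in $\pi_nP[j+8]$ consists
of elements $\iota\alpha+2^m\zeta_{j+8}\beta$. Taking $2^m=e$ gives the first
upper bound. If $l$ is odd, then $P_{-l}$ is filtered by mod $2$ Moore spectra,
so $2^{l-1}$ annihilates $\pi_{-2}P_{-l}$. Taking $m=w$ and letting $l$ be $w$
or $w+1$ gives the second upper bound.

For the first lower bound, let $\beta$ have order $e=2^m$. For the second, let
$\beta=1$ and $m=2^{j+3}>w/32$. We may assume that $m>10$, since
$\mu(n,w)\geq w$. The element $\zeta_{j+m-2}\beta$ projects to
$2^{m-9}\zeta_{j+7}\beta$, which is not in the image of $\iota$ by part (2) of
Theorem \ref{thm:main}. This projection factors through $P_{-w}$. Therefore
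$\mu(n,w)\geq2^{j+m-2}>2^{m-10}w$.
\end{proof}

By (\ref{eq:isotropy}), the number $\mu(n,w)-w$ is the least $d$ such that no
non-zero $\rho$-power torsion element of $\pi^{C_2}_{n+w,w}$ is divisible by
$\rho^d$. So Theorem \ref{thm:rate} says that $\rho$-divisibility in coweight $n$
records the exponent of the classical $(n+2)$-stem up to a bounded factor, and
that $\rho$-divisibility in coweight $-2$ grows exponentially with the stem. The
elements $\zeta_j$ have no $\R$-motivic analogues, since the $\R$-motivic stems
vanish in negative coweights.

Exponential behavior in degree $-2$ was anticipated by Mahowald's picture of the
stable EHP spectral sequence, in which elements of the image of $J$ are linked
to the Kervaire classes $\theta_j$ \cite{Mahowald82} \cite{MR93}
\cite[Section 1.5]{Ravenel}. A second sphere $S^{-2}$ also appears in the
conjecture of Mahowald and Ravenel on chromatic localizations of Lin's tower
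\cite{MR87}. However, $\theta_j$ does not exist for $j\geq7$ \cite{HHR}. Example
\ref{ex:long} shows that exponentially long differentials occur nevertheless.

Our method also applies to the Kervaire problem itself. Let $P_a^b$ be the
$b$-skeleton of $P_a$.

\begin{thm}
\label{thm:attach}
Let $N$ be a positive multiple of $2^v$, let $i\geq1$, and let $r$ be even with
$0<r<2^{v-i-2}$. The stable attaching map of the top cell of
$P^{N-1}_{N-1-r}$ is divisible by $2^i$.
\end{thm}

\begin{proof}
Put $M=2^{v-i}$. Proposition \ref{prop:Moore} gives a map
$S^{N-2}\cup_{N/M}e^{N-1}\map P_{N-1-r}$ that is non-zero on mod $2$ homology in
degree $N-1$. A cellular approximation has odd degree on the top cell. So an odd
multiple of the attaching map is divisible by $N/M$.
\end{proof}

When $N=2^{j+1}$, halving the attaching map of the top cell of $P_1^{N-1}$ is a
form of the strong Kervaire invariant problem, which asks for $\theta_j$ of
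order $2$ \cite{BJM}. This is impossible for $j\geq7$. Theorem \ref{thm:attach}
says that the attaching map can be halved for every $j$ when $r<N/8$. For
comparison, the solution of the vector field problem shows that the attaching
map is null only when $r$ is at most about $2j$.

We have not optimized the constants. In particular, the case $\beta=0$ of part
(2) of Theorem \ref{thm:main} bounds the degrees of Mahowald invariants
linearly, but it does not prove the Bredon--L\"offler conjecture.

The proof filters the $C_2$-equivariant sphere by means of configuration spaces
of points in $\R^3$, with $C_2$ acting by a reflection. A symmetric
configuration consists of a configuration in the mirror and a configuration in a
half-space. The half-space recovers the classical sphere, while the mirror
contributes an explicit tower that accounts for the elements $\zeta_j$. The
filtration rests on Mahowald's description of $H\F_2$ as a Thom spectrum
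\cite{Mahowald77}, and its first quotient is a version of the equivariant
Thom spectrum of Behrens and Wilson \cite{BW}. The idea of proving Lin's theorem
by descent to an equivariant Eilenberg--Mac\,Lane spectrum is due to Hahn and
Wilson \cite{HW}, who use a different resolution.

\subsection{Notation}
We write $S$ for the sphere spectrum, classical or equivariant, and $H$ for
$H\F_2$. Homology has $\F_2$ coefficients. The sign representation is $\sigma$,
and $h$ is the class of the free orbit in $\pi^{C_2}_{0,0}$. For a
$C_2$-spectrum $X$, we write $X^e$, $\Phi X$, and $X^t$ for the underlying
spectrum, the geometric fixed points, and the Tate construction. We put
\[
T_l(X)=\Sigma(S^{-l\sigma}\wedge X)_{hC_2},
\]
so that $T_l(S)=\Sigma P_{-l}$. There is a fiber sequence
\begin{equation}
\label{eq:Tate}
(S^{-l\sigma}\wedge X)^{hC_2}\map X^t\map T_l(X),
\end{equation}
and $\iota$ is the image of the unit of $\pi_0S^t$. We often use the fact that
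$2^m$ annihilates $\pi_m$ for $m>0$, which follows from the Adams vanishing line
\cite[Theorem 3.4.5]{Ravenel}.

\section{The configuration filtration}

Let $C(V)$ be the space of finite subsets of a representation $V$, graded by
the number of points. We refer to this grading as \emph{size}. The space $C(V)$
is a model for the free algebra on a point over the little discs operad of $V$.
Define
\[
F=\Sigma^\infty_+C(\R^2\oplus\sigma)=\bigvee_{a\geq0}F(a).
\]
This is a graded $E_2$-ring in $C_2$-spectra, and each $F(a)$ is finite. The
underlying ring $F^e$ is the free $E_3$-ring on the class $x$ of a single point.
By \cite[Chapter III]{CLM}, $H_*F^e$ is a polynomial algebra on classes
$x_{a,b}$ for $a,b\geq0$, where
\begin{equation}
\label{eq:generators}
x_{a,b}\ \textrm{has size $2^{a+b}$ and degree $2^a(2^{b+1}-1)-1$},
\end{equation}
and $x_{0,0}=x$. The degree of each generator is at most twice its size. Except
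for $x$, the degree is at least half of the size.

Let $\mathcal U$ be a complete universe. Since $S$ is a genuinely commutative
$C_2$-ring spectrum, sending a point to $h$ determines a ring map
$\Sigma^\infty_+C(\mathcal U)\map S$. Let $\theta\colon F\map S$ be its
restriction. We use $\theta$ to regard $S$ as a left $F$-module.

Let $F^{\geq k}$ be the graded submodule of $F$ in sizes at least $k$, and let
$F^{<k}$ be the quotient. Define
\[
W^k=F^{\geq k}\wedge_FS,\qquad Q_k=F^{<k}\wedge_FS,\qquad R=Q_1,
\qquad Y_k=Q_k^e.
\]
A graded $F$-module concentrated in one size is a module through the
augmentation $F\map F(0)=S$. So there are cofiber sequences
\begin{equation}
\label{eq:layers}
W^k\map S\map Q_k,\qquad F(k)\wedge R\map Q_{k+1}\map Q_k.
\end{equation}

\begin{lemma}
\label{lem:Y}
The spectrum $R^e$ is $H$. The homotopy of $Y_k$ lies in degrees $0$ through
$2k-2$, and $2^k$ annihilates the identity map of $Y_k$.
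\end{lemma}

\begin{proof}
As a relative smash product of $E_3$-rings, $R^e$ is an $E_2$-ring. It is
connective with $\pi_0=\F_2$, because $x$ is sent to $0$ on one side and to $2$
on the other. The Hopkins--Mahowald theorem says that an $E_2$-ring in which
$2=0$ receives a ring map from $H$ \cite[Theorem 5.1]{AB}. So $R^e$ is a wedge
of suspensions of $H$.

By (\ref{eq:generators}), the bar spectral sequence for $H_*R^e$ begins with an
exterior algebra on classes of degree $2^a(2^{b+1}-1)$. This algebra has the
same Poincar\'e series as $H_*H$, so the wedge has only one summand. The other
claims follow from (\ref{eq:generators}) and (\ref{eq:layers}).
\end{proof}

\begin{lemma}
\label{lem:x}
There are maps $x\colon W^a\map W^{a+1}$ such that:
\begin{enumerate}
\item
the composite of $x^m\colon W^a\map W^{a+m}$ with $W^{a+m}\map W^a$ is $h^m$.
\item
the underlying spectrum of the cofiber of $x$ has no homotopy below degree
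$(a+1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F$ is an $E_2$-ring, its category of graded modules is monoidal, and $x$
acts naturally on every module. This action raises size by one, so it gives a
map $F^{\geq a}\map F^{\geq a+1}$. Extension of scalars along $\theta$ is
monoidal and takes $x$ to $h$. This proves part (1).

The underlying homology of the cofiber of $F^{\geq a}\map F^{\geq a+1}$ has a
basis of monomials of size at least $a+1$ that do not involve $x$. Their degrees
are at least $(a+1)/2$. Extension of scalars preserves connectivity, which
proves part (2).
\end{proof}

The next two lemmas show that the filtration converges at a linear rate, first
on underlying spectra and then on homotopy orbits.

\begin{lemma}
\label{lem:underlying}
\mbox{}
\begin{enumerate}
\item
The group $\pi_0Y_b$ is $\Z/2^b$, generated by the unit. If $b\geq3n$, then the
kernel of $\pi_n\map\pi_nY_b$ is $2^b\pi_n$.
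\item
If $L\geq1$ and $n\leq L+1$, then the image of $\pi_nY_{5L}\map\pi_nY_{2L}$ is
contained in the image of $\pi_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with underlying spectra. By Lemma \ref{lem:x}, the map
$x\colon\pi_nW^a\map\pi_nW^{a+1}$ is onto when $a\geq2n$. For such $a$, the
image of $\pi_nW^{a+m}\map\pi_nW^a$ is therefore $2^m\pi_nW^a$.

When $n=0$, it follows that $\pi_0W^b$ is cyclic and maps isomorphically to
$2^b\pi_0$. When $n>0$, the image of $\pi_nW^{3n}$ in $\pi_n$ lies in
$2^n\pi_n=0$. This proves part (1).

For part (2), consider the boundary in $\pi_{n-1}W^{5L}$ of an element of
$\pi_nY_{5L}$. If $n\leq1$, then it is zero, because $W^{5L}$ is connective and
$\pi_0W^{5L}\map\pi_0$ is injective. Otherwise, its image in $\pi_{n-1}W^{2L}$
is divisible by $2^{3L}$. This group is annihilated by $2^{3L}$, since $2^{2L}$
annihilates $\pi_nY_{2L}$ and $2^L$ annihilates $\pi_{n-1}$.
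\end{proof}

\begin{lemma}
\label{lem:orbits}
Let $l$ be an odd integer of either sign, let $L\geq1$, and let $Z$ be a finite
spectrum of dimension at most $L-l$. The map
\[
[Z,T_l(W^{4L-2})]\map[Z,T_l(W^{2L-2})]
\]
is zero.
\end{lemma}

\begin{proof}
Put $k=2L-2$. For $a\geq k$, the cofiber of
$x\colon T_l(W^a)\map T_l(W^{a+1})$ has no homotopy below degree $L+1-l$, by
Lemma \ref{lem:x}. So every map from $Z$ to $T_l(W^{2k+2})$ factors through
$x^{k+2}$. It suffices to show that $h^{k+2}$ is null on $T_l(W^k)$.

The map $h$ is the composite
\[
T_l(W^k)\xrightarrow{\ \mathrm{tr}\ }\Sigma^{1-l}(W^k)^e
\xrightarrow{\ p\ }T_l(W^k)
\]
of the transfer and the projection. Let $g$ be the involution of $(W^k)^e$.
Since $l$ is odd, $\mathrm{tr}\circ p$ equals $1-g$. The relation $h^2=2h$ now
gives
\[
h^{k+2}=2^kh^2=2^k\,p\circ(1-g)\circ\mathrm{tr}.
\]
The involution of $S$ is trivial, so $1-g$ factors through the fiber
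$\Sigma^{-1}Y_k$ of $(W^k)^e\map S$. By Lemma \ref{lem:Y}, $2^k(1-g)$ is null.
\end{proof}

\section{The geometric fixed points}

Let $A=\Sigma^\infty_+C(\R^2)$ be the free $E_2$-ring on a class of size $1$ and
degree $0$.

\begin{lemma}
\label{lem:PhiF}
There is an equivalence of $E_2$-rings $\Phi F\simeq A\wedge F^e$, in which
$A(a)\wedge F^e(b)$ has size $a+2b$. The map $\Phi\theta$ is the smash product
of the augmentation of $A$ and the map $\theta^e$.
\end{lemma}

\begin{proof}
A symmetric configuration is determined by its points in the mirror and its
points in the upper half-space. So
\[
C(\R^2\oplus\sigma)^{C_2}=C(\R^2)\times C(\R^2\times\R_{>0}),
\]
which gives the first claim.

Similarly, $C(\mathcal U)^{C_2}$ is the product of the $E_\infty$-spaces of
configurations of fixed points and of free orbits. This product is also the
coproduct of $E_\infty$-spaces. Hence the $E_\infty$-ring map
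$\Sigma^\infty_+C(\mathcal U)^{C_2}\map S$ is the smash product of its two
restrictions. The inclusion of $C(\R^2\oplus\sigma)^{C_2}$ respects the two
factors. Each of its factors maps through a free $E_\infty$-space on a point, so
each restriction is determined by one value. A fixed point is sent to
$\Phi h=0$. A free orbit is sent to the geometric fixed points of the norm of
$h^e=2$, which is $2$.
\end{proof}

We regard $S$ as an $A$-module by the augmentation, which preserves size. So
\[
E_a=A^{<a}\wedge_AS
\]
is a graded spectrum, whose summand of size $m$ we call $E_a(m)$. Since
$A^{\geq a}\wedge_AS$ is concentrated in sizes at least $a$, we have
\begin{equation}
\label{eq:acyclic}
E_a(m)\simeq0\qquad\textrm{for $0<m<a$}.
\end{equation}

Put $D_M=E_{M+1}\wedge Y_M$. By Lemma \ref{lem:PhiF}, the quotient maps
\[
(\Phi F)^{<4M}\map A^{<M+1}\wedge(F^e)^{<M}\map(\Phi F)^{<M}
\]
induce maps
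\begin{equation}
\label{eq:box}
\Phi Q_{4M}\map D_M\map\Phi Q_M.
\end{equation}
These are compatible with the maps in both towers. Thus we must understand the
spectra $E_a(m)$.

The bar construction $J=E_1=S\wedge_AS$ is the free $E_1$-ring on a class $u$ of
size $1$ and degree $1$ \cite[Section 5.2.3]{HA}. In particular, $J(m)=S^m$. The
fiber of $E_{b+1}(m)\map E_b(m)$ is
\[
A(b)\wedge S^{m-b}
\]
for $0\leq b\leq m$. We call it the $b$th layer. The configuration space of $b$
points in the plane has the homotopy type of a complex of dimension at most $b$.
Therefore $E_{M+1}(m)$ has cells only in dimensions $m-M$ through $m$.

The coproduct of $J$ is a ring map, and $u$ is primitive for reasons of size. So
the component $J(m+t)\map J(m)\wedge J(t)$ has degree congruent to
$\binom{m+t}{m}$ modulo $2$. Because $u$ has odd degree, $u^2$ is primitive in
integral homology. Hence the degree is exactly $\binom{(m+t)/2}{m/2}$ when $m$
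and $t$ are even.

For a graded right $A$-module $X$, there is a natural coaction
\[
X\wedge_AS=X\wedge_AA\wedge_AS\map X\wedge_AS\wedge_AS=(X\wedge_AS)\wedge J.
\]
Taking $X=A^{<a}$ and projecting to $J(t)$, we obtain a map of towers
\[
\partial_t\colon E_a(m+t)\map\Sigma^tE_a(m).
\]

\begin{lemma}
\label{lem:partial}
Let $M$ be a power of $2$ that divides $t$.
\begin{enumerate}
\item
The map $\partial_t$ is an equivalence on the $b$th layer if $m-M<b\leq m$.
\item
If $0<m<M$, then $E_{m+1}(m+t)\simeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the $b$th layer, $\partial_t$ is the smash product of $A(b)$ with the
component $J(m-b+t)\map J(m-b)\wedge J(t)$ of the coproduct. The number
$\binom{m-b+t}{m-b}$ is odd when $0\leq m-b<M$. This proves part (1).

If $m<M$, then part (1) shows that
$\partial_t\colon E_{m+1}(m+t)\map\Sigma^tE_{m+1}(m)$ is an equivalence. The
target is contractible by (\ref{eq:acyclic}).
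\end{proof}

\begin{prop}
\label{prop:mirror}
Let $M\geq2$ be a power of $2$, and let $N$ be a positive multiple of $2M$.
\begin{enumerate}
\item
If $0<|i|<M$, then $E_{M+i+1}(N+i)\simeq0$.
\item
The spectrum $B_M=E_{M+1}(N)$ is a Moore spectrum $S^{N-1}\cup_{N/M}e^N$, and
the map $B_M\map E_1(N)=S^N$ collapses the bottom cell.
\item
If $4M$ divides $N$, then $B_{2M}\map B_M$ has degree $2$ on the bottom cell.
\end{enumerate}
\end{prop}

\begin{proof}
When $i<0$, part (1) follows from part (2) of Lemma \ref{lem:partial} with
$m=M+i$ and $t=N-M$. For $0\leq i<M$, consider the square
\[
\xymatrix@C+12pt{
E_{M+i+1}(N+i)\ar[r]^-{\partial_{N-M}}\ar[d]&\Sigma^{N-M}E_{M+i+1}(M+i)\ar[d]\\
E_{i+1}(N+i)\ar[r]_-{\partial_{N-M}}&\Sigma^{N-M}E_{i+1}(M+i).
}
\]
The vertical fibers are built from the layers with $i<b\leq M+i$. So the square
is a pullback, by part (1) of Lemma \ref{lem:partial}. The upper right corner is
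contractible by (\ref{eq:acyclic}).

If $i>0$, then both lower corners are contractible by part (2) of Lemma
\ref{lem:partial}. This finishes part (1).

If $i=0$, then the lower map is a self-map of $S^N$ of degree
$\binom{N/2}{M/2}$, and $B_M$ is its fiber. This degree is a $2$-local unit
times $N/M$. We normalize the bottom cell of $B_M$ so that the attaching map has
degree exactly $N/M$. This proves part (2).

The map $B_{2M}\map B_M$ lies over $S^N$. Its degree on the bottom cell is
therefore the ratio of the degrees of the attaching maps, which is $2$.
\end{proof}

\section{The Tate construction}

We will now transport Proposition \ref{prop:mirror} from $\Phi Q_k$ to $Q_k^t$.
The two spectra agree in high degrees, and the second one is periodic.

\begin{lemma}
\label{lem:Phi-Tate}
The map $\Phi R\map R^t$ induces the inclusion $\F_2[u]\map\F_2[u^{\pm1}]$ on
homotopy. The map $\pi_n\Phi Q_k\map\pi_nQ_k^t$ is an isomorphism if $n\geq k$.
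\end{lemma}

\begin{proof}
By Lemmas \ref{lem:Y} and \ref{lem:PhiF}, the $E_1$-ring $\Phi R$ is
$J\wedge H$, so its homotopy is $\F_2[u]$. Since $R^e=H$, the ring $\pi_*R^t$ is
the Tate cohomology of $\F_2$, which is a Laurent polynomial ring on a class of
degree $1$.

In the exact sequence
\[
\pi_1\Phi R\map\pi_0R_{hC_2}\map\pi_0R^{C_2},
\]
the generator of the middle group $\F_2$ maps to $h$. This is zero in $R$,
because $x$ maps both to $h$ and to $0$. So the first map is non-zero. It
factors through $\pi_1R^t$, so $u$ has non-zero image there. The first claim
follows by multiplicativity.

The cofiber $X$ of $\Phi R\map R^t$ is thus an $H$-module with homotopy in
negative degrees. Since $F(a)$ is finite, the corresponding cofiber for
$F(a)\wedge R$ is $\Phi F(a)\wedge X$. By Lemma \ref{lem:PhiF} and
(\ref{eq:generators}), the homology of $\Phi F(a)$ vanishes above degree $a$.
The second claim now follows from (\ref{eq:layers}).
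\end{proof}

\begin{lemma}
\label{lem:period}
Fix $K$, and let $N$ be a sufficiently large power of $2$. There are
isomorphisms
\[
\pi_nQ_k^t\cong\pi_{n+N}\Phi Q_k
\]
for $k\leq K$ and $n\geq-K$. They commute with the maps in the towers and with
the action of $\pi_*$. When $k=1$, the unit corresponds to $u^N$.
\end{lemma}

\begin{proof}
The vector bundle associated to $N\sigma$ is trivial on any given skeleton of
$BC_2$ when $N$ is sufficiently divisible by $2$. So we may assume that the
Postnikov truncations $\tau_{\leq2K}S^{N-N\sigma}$ and $\tau_{\leq2K}S$ are
equivalent as spectra with $C_2$-action. The underlying homotopy of $Q_k$ lies
in degrees $0$ through $2K$. Smashing with $Q_k$ and truncating again therefore
gives equivalences $S^{N-N\sigma}\wedge Q_k\simeq Q_k$ of spectra with
$C_2$-action, natural in $k$.

On Tate constructions, we obtain an equivalence of towers
$\Sigma^NQ_k^t\simeq Q_k^t$. Take $N\geq2K$ and apply Lemma
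\ref{lem:Phi-Tate}. The last claim holds because $u^N$ is the only non-zero
element of $\pi_N\Phi R$.
\end{proof}

We write $1$ for the image of the unit of $\pi_0S^t$ in $\pi_0Q_k^t$, and we
abbreviate $1\cdot\alpha$ to $\alpha$.

\begin{prop}
\label{prop:Tate}
Let $K$ be a power of $2$. There are elements $z_M$ of $\pi_{-1}Q_M^t$, for
powers of two $2\leq M\leq K$, such that $z_{2M}$ maps to $2z_M$. Moreover, the
following hold when $128M\leq K$ and $|n|\leq M$.
\begin{enumerate}
\item
Every element in the image of $\pi_nQ_{128M}^t\map\pi_nQ_M^t$ has the form
$\alpha+z_M\beta$, with $\alpha$ in $\pi_n$ and $\beta$ in $\pi_{n+1}$.
\item
If $\alpha+z_{32M}\beta=0$ in $\pi_nQ_{32M}^t$, then $\alpha$ and $4\beta$ are
divisible by $2^{8M}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $N$ as in Lemma \ref{lem:period}, and also divisible by $2^KK$. We use
that lemma to identify $\pi_nQ_k^t$ with $\pi_{n+N}\Phi Q_k$. The tower $D_M$
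splits as
\[
D_M=\bigvee_iE_{M+1}(N+i)\wedge Y_M.
\]
The summand with $i=0$ is $B_M\wedge Y_M$. Since $N/M$ annihilates $Y_M$, there
is a short exact sequence
\begin{equation}
\label{eq:ses}
0\map\pi_{n+1}Y_M\map\pi_{n+N}(B_M\wedge Y_M)\map\pi_nY_M\map0.
\end{equation}
Define $z_M$ to be the image of the bottom cell of $B_M$ under
$B_M\map D_M\map\Phi Q_M$. By part (3) of Proposition \ref{prop:mirror},
$z_{2M}$ maps to $2z_M$.

For $4M\leq K$, the maps in (\ref{eq:box}) and (\ref{eq:ses}) give a
$\pi_*$-linear map
\[
q\colon\pi_nQ_{4M}^t\map\pi_{n+N}(B_M\wedge Y_M)\map\pi_nY_M.
\]
The element $q(1)$ of $\Z/2^M$ is odd, by the last claim of Lemma
\ref{lem:period}.

For part (1), we first show that $\pi_{n+N}D_{8M}\map\pi_{n+N}D_M$ is zero on
each summand with $i\neq0$. The homotopy of $E_{M+1}(N+i)\wedge Y_M$ lies in
degrees $N+i-M$ through $N+i+2M$. So we may assume that $|i|\leq3M$. Then
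$E_{8M+1}(N+i)\map E_{M+1}(N+i)$ factors through $E_{4M+i+1}(N+i)$, which is
contractible by part (1) of Proposition \ref{prop:mirror}.

Now let $\xi$ belong to $\pi_nQ_{128M}^t$. By part (2) of Lemma
\ref{lem:underlying} with $L=4M$, the image of $q(\xi)$ in $\pi_nY_{8M}$ comes
from $\pi_n$. Since $q(1)$ is odd, there is an $\alpha$ in $\pi_n$ such that
$q(\xi-\alpha)$ maps to zero in $\pi_nY_{8M}$. By (\ref{eq:ses}), the component
of $\xi-\alpha$ in $\pi_{n+N}(B_{8M}\wedge Y_{8M})$ comes from an element of
$\pi_{n+1}Y_{8M}$. By the same lemma with $L=M$, the image of this element in
$\pi_{n+1}Y_M$ comes from some $\beta'$ in $\pi_{n+1}$. All other components of
$\xi-\alpha$ vanish in $D_M$. Therefore $\xi$ maps to $\alpha+8z_M\beta'$.

For part (2), map the given relation to $\pi_{n+N}(B_{8M}\wedge Y_{8M})$.
Applying $q$ shows that $\alpha$ vanishes in $\pi_nY_{8M}$. By part (1) of Lemma
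\ref{lem:underlying}, $\alpha$ is divisible by $2^{8M}$. Hence its image in
$\pi_{n+N}(B_{8M}\wedge Y_{8M})$ is zero, by Lemma \ref{lem:Y}. The element
$z_{32M}$ maps to $4$ times the bottom cell. So (\ref{eq:ses}) shows that
$4\beta$ vanishes in $\pi_{n+1}Y_{8M}$. Since $8M\geq3(n+1)$, part (1) of Lemma
\ref{lem:underlying} shows that $4\beta$ is divisible by $2^{8M}$.
\end{proof}

\section{The stunted projective spectra}

It remains to compare $Q_k^t$ with $T_l(S)=\Sigma P_{-l}$. Both spectra map to
$T_l(Q_k)$.

\begin{lemma}
\label{lem:compare}
Let $l$ be odd.
\begin{enumerate}
\item
The map $\pi_nQ_k^t\map\pi_nT_l(Q_k)$ is an isomorphism if $n+l\geq2k$.
\item
Let $L\geq1$ and $n+l\leq L$. For each $\xi$ in $\pi_nQ_{8L}^t$, there is a
unique element $\lambda(\xi)$ of $\pi_nT_l(S)$ with the same image as $\xi$ in
$\pi_nT_l(Q_{4L-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Y}, the homotopy of $(S^{-l\sigma}\wedge Q_k)^{hC_2}$ vanishes
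above degree $2k-2-l$. Part (1) follows from (\ref{eq:Tate}).

By Lemma \ref{lem:orbits}, the map $\pi_nT_l(W^{4L-2})\map\pi_nT_l(S)$ is zero.
This gives uniqueness in part (2). The same lemma, with $2L$ in place of $L$,
shows that $\pi_{n-1}T_l(W^{8L})\map\pi_{n-1}T_l(W^{4L-2})$ is zero. This gives
existence.
\end{proof}

By uniqueness, $\lambda$ is $\pi_*$-linear in the range where it is defined, it
is compatible with the maps that decrease $l$ or $L$, and $\lambda(1)=\iota$.

\begin{prop}
\label{prop:finite}
For each $j_0$, there are elements $\zeta_j$ for $1\leq j\leq j_0$ that satisfy
all of the assertions of Theorem \ref{thm:main} that involve only these
elements.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:Tate} with $K=2^{j_0+11}$. Using part (2) of Lemma
\ref{lem:compare} with $l=2^j-1$ and $L=2^{j+1}$, define
\[
\zeta_j=\lambda(z_{2^{j+4}})\in\pi_{-1}T_l(S)=\pi_{-2}P[j].
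\]
Then $\zeta_{j+1}$ projects to $2\zeta_j$. Let $|n|<2^j$, and put $m=n+1$, so
that $|m|\leq2^j$.

For part (1) of the theorem, let $\xi$ belong to
$\pi_nP[j+13]=\pi_mT_{l'}(S)$, where $l'=2^{j+13}-1$. Put $k=2^{j+11}$. Since
$m+l'\geq2k$, the image of $\xi$ in $\pi_mT_{l'}(Q_k)$ lifts to $\pi_mQ_k^t$. By
part (1) of Proposition \ref{prop:Tate} with $M=2^{j+4}$, this lift maps to an
element $\alpha+z_M\beta$ of $\pi_mQ_M^t$. The image of $\xi$ in $\pi_nP[j]$ has
the property that characterizes $\lambda(\alpha+z_M\beta)$. So it equals
$\iota\alpha+\zeta_j\beta$.

For part (2) of the theorem, put $l'=2^{j+7}-1$ and $k=2^{j+5}$. The elements
$\zeta_{j+7}$ and $2^6z_k$ have the same image in $\pi_{-1}T_{l'}(Q_k)$. Suppose
that $\iota\alpha+\zeta_{j+7}\beta=0$. Since $m+l'\geq2k$, part (1) of Lemma
\ref{lem:compare} shows that $\alpha+2^6z_k\beta=0$ in $\pi_mQ_k^t$. Part (2) of
Proposition \ref{prop:Tate} with $M=2^j$ shows that $\alpha$ and $2^8\beta$ are
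divisible by $2^{2^{j+3}}$.
\end{proof}

\begin{prop}
\label{prop:Moore}
Let $M$ be a power of $2$, let $N$ be a positive multiple of $2M$, and let $r$
be even with $0<r<M/4$. There is a map
\[
S^{N-2}\cup_{N/M}e^{N-1}\map P_{N-1-r}
\]
that is non-zero on $H_{N-1}$.
\end{prop}

\begin{proof}
Put $l=r+1-N$ and $L=M/4$. Then $l$ is odd, and the Moore spectrum $B_M$ of
Proposition \ref{prop:mirror} has dimension $N\leq L-l$. Consider the composite
\[
B_M\map D_M\map\Phi Q_M\map Q_M^t\map T_l(Q_M).
\]
By Lemma \ref{lem:orbits} with $Z=\Sigma^{-1}B_M$, its projection to
$T_l(Q_{2L-2})$ lifts to a map $f\colon B_M\map T_l(S)$.

The action of $C_2$ on $R^e=H$ is necessarily trivial. So $T_l(S)\map T_l(R)$ is
the Hurewicz map $T_l(S)\map H\wedge T_l(S)$. By construction, its composite
with $f$ is
\[
B_M\map S^N\xrightarrow{\ u^N\ }R^t\map T_l(R).
\]
Since $N+l\geq2$, part (1) of Lemma \ref{lem:compare} shows that $u^N$ maps to
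the non-zero element of $H_NT_l(S)$. Therefore $f$ is non-zero on $H_N$, and
$\Sigma^{-1}f$ is the desired map.
\end{proof}

\begin{ex}
\label{ex:long}
Let $j\geq16$, and choose $i$ with $j<2^{i+3}\leq2j$. The element $\zeta_j$
projects to $2^{j-i-7}\zeta_{i+7}$, which is non-zero by part (2) of Theorem
\ref{thm:main}. Let $w$ be least such that the image $y$ of $\zeta_j$ in
$\pi_{-2}P_{-w}$ is non-zero. Then $w<2^{i+7}\leq32j$, and $y$ comes from the
bottom cell of $P_{-w}$.

By construction, $y$ lifts to $P[j]$. It does not lift to $P[j+14]$. Indeed, by
part (1) of Theorem \ref{thm:main}, the image of $\pi_{-2}P[j+14]$ in
$\pi_{-2}P[j+1]$ consists of multiples of $\zeta_{j+1}$, and these project to
even multiples of $y$.

Thus the Atiyah--Hirzebruch spectral sequence for the tower of stunted
projective spectra has a non-zero differential out of total degree $-2$, whose
source has coefficient in a stem less than $32j$ and whose target has
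coefficient in a stem between $2^j-3$ and $2^{j+14}$. These are the orders of
magnitude that the Kervaire classes would have produced. We do not identify the
targets.

In equivariant terms, $y$ is a non-zero element of $\pi^{C_2}_{w-2,w}$, with
$w<32j$, that is annihilated by $\rho$ and is divisible by $\rho^{2^j-1-w}$ but
not by $\rho^{2^{j+14}}$.
\end{ex}

\end{document}
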